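\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}{Corollary}
\renewcommand{\themaincorollary}{\Alph{maincorollary}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\one}{\mathbf 1}

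\begin{document}

\title[Typical volume expanding maps]{Typical volume expanding maps: spectral gap, decay of correlations and strong stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study volume expanding local diffeomorphisms of a closed manifold of any dimension, with no dominated splitting and no bound on the contraction. For an open and dense set of these maps in the $C^r$ topology, $2\le r\le\infty$, and for almost every parameter of a generic family, the Ruelle-Perron-Frobenius operator has a spectral gap on a Sobolev space. The range of Sobolev exponents is sharp. It follows that there are finitely many physical measures, that they describe almost every orbit, that they mix exponentially up to a period, and that they are strongly stable under deterministic and random perturbations. This proves the ergodic form of the Palis conjecture in this class. We also prove that exponential mixing is $C^r$ open and dense among all non-invertible local diffeomorphisms that preserve volume.
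\end{abstract}

\maketitle

\section{Introduction}

The statistical theory of expanding maps rests on a spectral gap for the Ruelle-Perron-Frobenius operator. The gap gives an invariant density, exponential decay of correlations, limit theorems and stability under perturbations. How much of this survives when the map also contracts is a basic question of non-uniformly hyperbolic dynamics.

One line of work assumes that expansion prevails in every direction. Alves, Bonatti and Viana \cite{ABV} constructed physical measures when this happens along almost every orbit. Varandas and Viana \cite{VV} built equilibrium states for maps whose contraction is weak and confined to a few inverse branches. For those maps and potentials of small variation, Castro and Varandas \cite{CV} proved a spectral gap on H\"older and $C^r$ functions. They deduced exponential mixing and strong stability, and differentiability results followed in \cite{BCV}. Their smallness condition excludes, in general, the potential $-\log|\det Df|$ that governs physical measures. Recent advances by means of symbolic dynamics include \cite{DL}, on measures of maximal entropy, and \cite{COSY}, on diffeomorphisms that are expanding on average.

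A second line gives up hypotheses on the expansion and asks what is typical. Palis \cite{Pa} conjectured that a dense set of systems, and almost every member of a generic family, has finitely many physical measures, that their basins cover almost every point, and that they are stochastically stable. In finite smoothness the statement about families fails for local diffeomorphisms of surfaces, by a theorem of Berger \cite{Be}. In the positive direction, Tsujii \cite{T05} proved the finiteness for generic partially hyperbolic surface endomorphisms. Transversality between unstable directions has also given smooth densities, spectral gaps and linear response for several partially hyperbolic classes \cite{T01,AGT,BB,Zh,CL}. In \cite{T23}, Tsujii isolated an open condition, \emph{virtual expansion}, which needs no invariant splitting and implies quasi-compactness on a Sobolev space. The question of whether this condition is typical among volume expanding maps goes back to that paper.

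In this article we answer the question affirmatively, in every dimension and in every class $C^r$ with $r\ge2$. Thus the conclusions of \cite{CV} on mixing and stability hold for the physical measures of typical volume expanding maps, up to finitely many components, however strongly the maps contract some directions.

Every non-invertible local diffeomorphism that preserves volume is volume expanding. In that class we prove more: exponential mixing is open and dense. This is a non-invertible counterpart of the stable ergodicity conjecture of Pugh and Shub \cite{PS}, with no partial hyperbolicity. For diffeomorphisms the same statement is false, by KAM theory. Open sets of stably ergodic conservative endomorphisms of the two-torus were found in \cite{ACS}, and a spectral gap related to Tsujii's was obtained for conservative random diffeomorphisms in \cite{DD}.

Virtual expansion asks that a certain weighted sum over the preimages of a covector be small for \emph{every} covector. Volume expansion makes it small \emph{on average}. We pass from the average to the supremum by a random perturbation that acts independently on many preimages, an idea that we take from \cite{T05}. Without domination there is a new difficulty: backward orbits return to the perturbed region, and these returns cannot be neglected. We perturb at an exponentially small scale. A returning orbit then has a prescribed itinerary during a definite fraction of the time, so the returning orbits carry an exponentially small part of the \emph{a priori} bound for the sum. One perturbation therefore improves the growth rate of the sum by a definite amount, and the argument can be repeated.

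We do not treat maps with critical points or with volume contracting periodic orbits. In the latter case Theorem~\ref{thm.gap} shows that no gap exists on the spaces we use.

Section~\ref{s.statements} contains the statements and Section~\ref{s.prelim} the preparatory lemmas. Typical maps are shown to be virtually expanding in Section~\ref{s.typical}. The spectral gap and its statistical consequences are in Section~\ref{s.gap}. In Section~\ref{s.stability} we prove the stability results and apply them to conservative maps. Section~\ref{s.examples} gives examples.

\section{Statement of the main results}\label{s.statements}

\subsection{Setting}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$, whose volume $m$ has total mass one. (In dimension one, volume expanding maps are expanding.) Let $r\in\{2,3,\dots,\infty\}$. For a $C^r$ local diffeomorphism $f:M\to M$, write $\deg f$ for the number of preimages of a point and $J^n_f=|\det Df^n|$. The Ruelle-Perron-Frobenius operator of the potential $-\log J_f$ is
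$$
\cL_fu(y)=\sum_{f(x)=y}\frac{u(x)}{J_f(x)} .
$$
It is positive and preserves integrals, so it does not increase the $L^1$ norm. We write $\|\cdot\|_\sigma$ for the norm of the $L^2$ Sobolev space $H^\sigma=H^\sigma(M)$. We say that $\cL_f$ has a \emph{spectral gap} on $H^\sigma$ if its spectral radius is $1$ and its essential spectral radius is less than $1$. This allows finitely many eigenvalues on the unit circle.

We use three spaces of $C^r$ local diffeomorphisms, each with the $C^r$ topology.
\begin{itemize}
\item $\cV^r$ consists of the \emph{volume expanding} maps: for some $n$, $J_f^n>1$ everywhere.
\item $\cV^r_\sigma$, for $\sigma>0$, consists of the maps such that, for some $n$,
$$
\|Df^n(x)^{-1}\|^{2\sigma}<J^n_f(x)\quad\text{for every }x\in M .
$$
\item $\cC^r$ consists of the maps with $f_*m=m$ and $\deg f\ge2$.
\end{itemize}
The open sets $\cV^r_\sigma$ increase as $\sigma$ decreases, and their union is $\cV^r$ (see Lemma~\ref{l.linear}). For $f\in\cC^r$ we have $\sum_{f(x)=y}J_f(x)^{-1}=1$, so $J_f>1$. Hence $\cC^r\subset\cV^r$.

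\subsection{Virtually expanding maps}

Let $X$ be the unit cotangent bundle of $M$ with its normalized volume. A local diffeomorphism $g$ induces a covering map $\hat g:X\to X$, and we attach a weight to it:
$$
\hat g(x,\eta)=\Big(g(x),\frac{(Dg(x)^*)^{-1}\eta}{|(Dg(x)^*)^{-1}\eta|}\Big),
\qquad
w^n_g(x,\eta)=\frac{|(Dg^n(x)^*)^{-1}\eta|^{2\sigma}}{J^n_g(x)} .
$$
The weight is multiplicative along orbits of $\hat g$. For $z=(y,\xi)\in X$ put
$$
b_n(g,z)=\sum_{\hat g^n(\zeta)=z}w^n_g(\zeta)
=\sum_{g^n(x)=y}\frac{1}{J_g^n(x)\,|Dg^n(x)^*\xi|^{2\sigma}},
\qquad B_n(g)=\max_z b_n(g,z).
$$
The sequence $B_n(g)$ is submultiplicative, and each term is continuous in the $C^1$ topology. Let
$$
A(g)=\lim_n\tfrac1n\log B_n(g)=\inf_n\tfrac1n\log B_n(g).
$$
Following \cite{T23}, we call $g$ \emph{virtually expanding} with exponent $\sigma$ if $A(g)<0$. We denote by $\cG^r_\sigma$ the set of these maps. It is $C^1$ open, and it is contained in $\cV^r_\sigma$ because $w_g^n\le B_n(g)$. Let $\cG^r=\bigcup_{0<\sigma<1}\cG^r_\sigma$.

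\subsection{Statement of the main results}

The first theorem says that the obvious obstruction to a spectral gap is typically the only one.

\begin{maintheorem}\label{thm.gap}
Let $0<\sigma<r-1$.
\begin{enumerate}
\item If $\cL_f$ has a spectral gap on $H^\sigma$, then $f\in\cV^r_\sigma$.
\item The set $\cG^r_\sigma$ is open and dense in $\cV^r_\sigma$, and $\cL_f$ has a spectral gap on $H^\sigma$ for every $f\in\cG^r_\sigma$.
\end{enumerate}
In particular, $\cG^r$ is open and dense in the space $\cV^r$ of volume expanding maps.
\end{maintheorem}

The \emph{basin} of an invariant probability $\mu$ is the set of points whose empirical measures converge to $\mu$. The measure is \emph{physical} if its basin has positive volume.

\begin{maincorollary}\label{cor.decay}
Let $f\in\cG^r_\sigma$ with $0<\sigma<r-1$. Then $f$ has finitely many physical measures. They are ergodic, they have densities in $H^\sigma$, and their basins cover almost every point. There is $p\ge1$ such that each of them is the average of finitely many $f^p$-invariant probabilities $\mu_i$, cyclically permuted by $f$, with the following property. For every $\alpha\in(0,1]$ there are $C>0$ and $\theta<1$ such that
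$$
\Big|\int (u\circ f^{pn})\,v\,d\mu_i-\int u\,d\mu_i\int v\,d\mu_i\Big|
\le C\theta^n\|u\|_{L^\infty}\|v\|_{C^\alpha}
$$
for all $u\in L^\infty(m)$, $v\in C^\alpha(M)$ and $n\ge1$.
\end{maincorollary}

\begin{maincorollary}\label{cor.clt}
If $\mu$ is one of these measures and $v$ is a real H\"older function, then $n^{-1/2}\sum_{i<n}(v\circ f^i-\int v\,d\mu)$ converges in law under $\mu$ to a centred Gaussian, possibly degenerate.
\end{maincorollary}

These properties are also typical in the sense of measure. A \emph{$C^r$ family} is a $C^r$ map $(t,x)\mapsto f_t(x)$ on $[0,1]^s\times M$.

\begin{maintheorem}\label{thm.families}
For every $s\ge1$ there is a residual set of $C^r$ families of volume expanding maps for which $\{t:f_t\in\cG^r\}$ is open and has full Lebesgue measure in $[0,1]^s$.
\end{maintheorem}

For conservative maps, typically there is a single component and no period.

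\begin{maintheorem}\label{thm.conservative}
There is an open and dense subset of $\cC^r$, contained in $\cG^r$, on which the volume is exponentially mixing. That is, the estimate of Corollary~\ref{cor.decay} holds with $p=1$ and $\mu_i=m$.
\end{maintheorem}

\subsubsection*{Stability results}

A random perturbation of $f$ is a probability $\nu$ on a neighbourhood of $f$. Its integrated operator is $\cL_\nu=\int\cL_g\,d\nu(g)$, and the fixed densities of $\cL_\nu$ are those of the absolutely continuous stationary measures. We make no non-degeneracy assumption, so $\nu=\delta_g$ covers deterministic perturbations.

\begin{maintheorem}\label{thm.stability}
Let $f\in\cG^r_\sigma$ with $0<\sigma<r-1$. There are a $C^r$ neighbourhood $\cN$ of $f$ and $C,\kappa>0$ with the following property. Let $\nu$ be a probability on $\cN$ supported within $C^1$ distance $\varepsilon$ of $f$. Then $\cL_\nu$ has a spectral gap on $H^\sigma$, and $\dim\ker(\cL_\nu-I)$ lies between $1$ and the number of physical measures of $f$. Every stationary probability density is within $C\varepsilon^\kappa$, in $L^1$, of a convex combination of the densities of those measures.
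\end{maintheorem}

\begin{maintheorem}\label{thm.response}
Let $\sigma>1$ and $0<\sigma'<\sigma-1$. The set $\cG^\infty_\sigma\cap\cG^\infty_{\sigma'}$ is open and dense in $\cV^\infty_\sigma$. Let $f_t$ be a smooth curve such that $f=f_0$ belongs to this set and has a unique physical measure. Then $f_t$ has a unique physical measure $h_tm$ for small $t$, and in $H^{\sigma'}$
$$
\frac{d}{dt}h_t\Big|_{t=0}=-(I-\cL_f)^{-1}\cL_f\dv(h_0Y),
\qquad Y=Df^{-1}\,\partial_tf_t|_{t=0}.
$$
Here the inverse is taken on functions of zero mean.
\end{maintheorem}

\section{Preliminaries}\label{s.prelim}

\subsection{Uniform estimates for the weights}

\begin{lemma}\label{l.linear}
Let $L$ be an isomorphism between $d$-dimensional Euclidean spaces, and let $W=|\det L|^{-1}\|L^{-1}\|^{2\sigma}$. Then
$$
|\det L|^{-1}\le W^{\frac{d}{d+2\sigma}}
\qquad\text{and}\qquad
\int|L^*\xi|^{-2\sigma}\,d\xi\le W^{\frac{2\sigma}{d+2\sigma}},
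$$
where $d\xi$ is the normalized measure on the unit sphere.
\end{lemma}

\begin{proof}
Put $J=|\det L|$. The first inequality follows from $\|L^{-1}\|\ge J^{-1/d}$. Computing the volume of the ellipsoid $\{|L^*\xi|\le1\}$ gives $\int|L^*\xi|^{-d}d\xi=J^{-1}$. If $2\sigma\le d$, Jensen's inequality bounds the integral in the statement by $J^{-2\sigma/d}$. If $2\sigma>d$, that integral is at most
$$
\|L^{-1}\|^{2\sigma-d}J^{-1}=W^{1-d/(2\sigma)}J^{-d/(2\sigma)}.
$$
In both cases the first inequality gives the second.
\end{proof}

So $W<1$ implies $J>1$. It also implies $J^{-1}\|L^{-1}\|^{2\sigma'}<1$ for $\sigma'<\sigma$, since this number lies between $J^{-1}$ and $W$. This justifies the assertions on $\cV^r_\sigma$ made in Section~\ref{s.statements}.

\begin{lemma}\label{l.uniform}
Every compact subset of $\cV^2_\sigma$ has a $C^2$ open neighbourhood $\cU$ and constants $K\ge1$, $c>0$, $\Lambda\ge2$ such that, for all $g\in\cU$ and $n\ge1$:
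\begin{itemize}
\item[(U1)] $w^n_g\le Ke^{-cn}$ and $\int_X b_n(g,z)\,dz\le Ke^{-cn}$;
\item[(U2)] $g$ is $\Lambda$-Lipschitz, $\deg g\le\Lambda$, and distinct points of $g^{-n}(y)$ are at distance at least $\Lambda^{-n}$;
\item[(U3)] $b_n(g,z)\le e^2b_n(g,z')$ whenever $\dist(z,z')\le\Lambda^{-n-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to treat a neighbourhood of one map. The condition defining $\cV^2_\sigma$ says that $\max w^n_g<1$ for some $n$. It is open, and it gives the first part of (U1) by multiplicativity. A change of variables gives
$$
\int_Xb_n(g,z)\,dz=\int_M\int|Dg^n(x)^*\xi|^{-2\sigma}\,d\xi\,dm(x).
$$
So the second part follows from Lemma~\ref{l.linear} after decreasing $c$.

Choose $\Lambda\ge2$ that bounds $\deg g$, $\|(D\hat g)^{-1}\|$ and the Lipschitz constants of $g$ and $\log w^1_g$. Require also that distinct points with the same image be at distance at least $\Lambda^{-1}$. If $x\ne x'$ and $g^nx=g^nx'$, then $\dist(g^ix,g^ix')\ge\Lambda^{-1}$ for some $i<n$, which gives (U2). For (U3), lift a geodesic from $z$ to $z'$. This pairs the preimages, and the logarithms of paired weights differ by at most $\sum_{i=1}^n\Lambda^{i+1}\dist(z,z')\le2$.
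\end{proof}

\subsection{Combinatorial estimates for preimages}

The next lemma selects preimages whose orbits interact very little. We set $B_0=1$.

\begin{lemma}\label{l.comb}
Let $g\in\cU$, $y\in M$ and $j,k\ge1$, with $\Lambda^j>24$, and put $\rho=\Lambda^{-4j}$. Every set of at least $4kj$ points of $g^{-j}(y)$ contains distinct points $x_1,\dots,x_k$ such that the set $Q=\bigcup_iB(x_i,6\rho)$ has the following properties.
\begin{enumerate}
\item $g^t(x_i)\notin Q$ for all $i$ and $1\le t\le j$.
\item Let $n>j$ and let $\zeta_i\in X$ lie over $x_i$. The sum of $w^n_g(x,\eta)$ over those $(x,\eta)\in\hat g^{-n}(\zeta_i)$ for which $\{x,gx,\dots,g^{n-1}x\}$ meets $Q$ is at most
$$
kKe^{-cj}\sum_{t=j+1}^nB_{t-j}(g)B_{n-t}(g).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\rho'=6\rho\Lambda^j$. By (U2), a closed ball of radius $2\Lambda^j\rho'=12\Lambda^{-2j}$ contains at most one point of any set $g^{-j}(y')$. For $x,x'\in g^{-j}(y)$, write $x\to x'$ if $\dist(g^tx,x')\le\rho'$ for some $1\le t\le j$. At most $j$ arrows leave each point.

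Suppose that $x\to x$, with return time $t$. Let $l$ be the least integer with $lt\ge j$. Then
$$
\dist(g^{lt}x,x)\le\sum_{i<l}\Lambda^{it}\rho'\le2\Lambda^j\rho',
$$
and $g^{lt}x$ is one of $y,gy,\dots,g^{j-1}y$. So there are at most $j$ such points $x$, and we discard them. At least $k(2j+1)$ points remain. Every nonempty subset of them contains a point joined to at most $2j$ others of the subset. A greedy choice therefore gives $x_1,\dots,x_k$ with no arrow between them. This implies (1).

For (2), consider a backward orbit of $x_i$ that lies in $B(x_{i'},6\rho)$ after $t$ steps. If $1\le t\le j$, then $\dist(g^tx_{i'},x_i)\le\rho'$, which is excluded. So $j<t\le n$. Fix $t$ and $i'$, and split the orbit into blocks of lengths $t-j$, $j$ and $n-t$. The first blocks have total weight at most $B_{t-j}(g)$. Given the first block, there is at most one second block ending in $B(x_{i'},6\rho)$, and its weight is at most $Ke^{-cj}$. Given both, the third blocks have total weight at most $B_{n-t}(g)$. Now sum over $t$ and $i'$.
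\end{proof}

\subsection{Local perturbations}\label{s.local}

All our perturbations preserve volume, so they serve for $\cV^r$ and $\cC^r$ at once. We measure $C^R$ distances in a fixed embedding of $M$ in a Euclidean space.

\begin{lemma}\label{l.local}
Let $R\ge2$ be an integer. There are $C,D>0$ such that, for all small $\rho$ and all $o\in M$, there is a smooth family $\psi_\omega$ of $C^\infty$ volume preserving diffeomorphisms with the following properties. The parameter $\omega$ ranges over a Euclidean ball, and $\psi_0=\id$.
\begin{enumerate}
\item $\psi_\omega$ has compact support in $B(o,4\rho)$, and $\|\psi_\omega-\id\|_{C^R}\le C\rho^{d+2}$.
\item If $\zeta\in X$ lies over $\overline B(o,2\rho)$, then $\omega\mapsto\hat\psi_\omega(\zeta)$ is a submersion. For uniformly distributed $\omega$, the law of $\hat\psi_\omega(\zeta)$ has density at most $\rho^{-D}$.
\item If a measurable set $E$ fills exactly half of the volume of $B(o,\rho)$, then $m(E\triangle\psi_\omega^{-1}E)\ge\rho^D$ for some $\omega$.
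\end{enumerate}
\end{lemma}

\begin{proof}
Take a volume preserving chart centred at $o$, isometric at $o$, with derivatives bounded independently of $o$. Dilate it by $\rho^{-1}$. For $\omega=(v,U)\in\R^d\times\mathfrak{sl}_d(\R)$, the field $v+Ux$ is divergence free. Its contraction with the volume form has a primitive that is linear in $\omega$. Cutting off the primitive gives a divergence free field that equals $v+Ux$ for $|x|\le3$ and vanishes for $|x|\ge7/2$. Let $\psi_\omega$ be its time-one map, for $|\omega|\le\delta:=\rho^{R+d+1}$. Undoing the dilation gives $\|\psi_\omega-\id\|_{C^R}\le C\delta\rho^{1-R}$, which is (1).

For $|x|\le5/2$, the map $\psi_\omega$ is the affine map $\exp\omega$. Since $d\ge2$, volume preserving affine maps act transitively on the cotangent directions of $\R^d$. Hence $\omega\mapsto\widehat{\exp\omega}(\zeta)$ is a submersion on a fixed neighbourhood of $0$, uniformly in $\zeta$. It sends Lebesgue measure on a fixed small ball to a measure with bounded density. Restricting to $|\omega|\le\delta$, normalizing and undoing the dilation cost only a power of $\rho^{-1}$. This proves (2).

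For (3), let $B$ be the unit ball of the dilated chart. Both $E$ and its complement fill at least a third of $B$. So $\iint_{B\times B}|\one_E(x)-\one_E(x')|$ is bounded below by a positive constant. Divide the segment from $x$ to $x'$ into $\lceil2/\delta\rceil$ equal steps. The triangle inequality yields $v$ with $|v|\le\delta$ and
$$
\int_B|\one_E(x+v)-\one_E(x)|\,dx\ge\delta/C.
$$
Take $\omega=(v,0)$ and increase $D$.
\end{proof}

Let $O_\rho\subset M$ be a maximal $\rho$-separated set, so that $\#O_\rho\le C\rho^{-d}$. Choose the diffeomorphisms $\psi_o$, $o\in O_\rho$, from Lemma~\ref{l.local} with independent uniform parameters. Let $\varphi_\rho$ be their composition in a fixed order. The sum of the numbers $\|\psi_o-\id\|_{C^R}$ is $O(\rho^2)$. Hence, for small $\rho$, the composition of any subfamily is $O(\rho^2)$-close to the identity in $C^R$. Moreover, a point travels a total distance less than $\rho/2$ while the factors, or their inverses, are applied to it.

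\subsection{Sobolev spaces}

Let $0<\sigma<r-1$. If $r=\infty$, replace it in this subsection by an integer larger than $\sigma+1$. For functions supported in a small ball, the norm of $H^\sigma(M)$ is uniformly equivalent to that of $H^\sigma(\R^d)$ in the normal chart. The following lemma is standard.

\begin{lemma}\label{l.sobolev}
There is $C_0$, depending only on $M$ and $\sigma$, with the following properties.
\begin{enumerate}
\item If $\chi_i\in C^r(M)$ are finitely many real functions with $\sum\chi_i^2=1$, then
$$
C_0^{-1}\|u\|^2_\sigma-C\|u\|_{L^2}^2\le\sum_i\|\chi_iu\|_\sigma^2\le C_0\|u\|_\sigma^2+C\|u\|_{L^2}^2 .
$$
\item Let $\Psi$ be a $C^r$ diffeomorphism between open sets of $\R^d$ with $\|D\Psi^{\pm1}\|\le2$, and let $a\in C^{r-1}$ satisfy $|a|\le2$. For $u$ supported in a given compact subset of the domain,
$$
\|(au)\circ\Psi^{-1}\|_\sigma\le C_0\|u\|_\sigma+C\|u\|_{L^2}.
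$$
\end{enumerate}
The constant $C$ depends on the number and the norms of the $\chi_i$, on the norms of $\Psi$ and $a$, and on the distance from the support to the boundary of the domain.
\end{lemma}

\begin{proof}
Write $\sigma=l+\alpha$ with $l$ an integer and $0\le\alpha<1$. In a chart, up to terms of lower order, $\|u\|_\sigma^2$ is comparable to $\|D^lu\|_{L^2}^2$ if $\alpha=0$. If $\alpha>0$, it is comparable to
$$
\iint\frac{|D^lu(x)-D^lu(x')|^2}{|x-x'|^{d+2\alpha}}\,dx\,dx',
$$
and the part of this integral away from the diagonal is also of lower order. Expand by the Leibniz and chain rules. Since $l\le r-2$, all the coefficients are $C^1$. The terms in which all derivatives and the difference fall on $u$ are controlled by $\sum\chi_i^2=1$, by $\sup|a|$ and by $\|D\Psi^{\pm1}\|$. They give the constant $C_0$. The other terms are at most $C\|u\|_{\sigma''}$ for some $\sigma''<\sigma$. They are absorbed by $\|u\|_{\sigma''}\le\epsilon\|u\|_\sigma+C_\epsilon\|u\|_{L^2}$.
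\end{proof}

We combine the theorem of Ionescu Tulcea and Marinescu \cite{ITM} with the asymptotic periodicity theorem of Lasota, Li and Yorke \cite{LLY}. Both apply because $H^\sigma$ is dense in $L^1$ and its unit ball is compact in $L^1$.

\begin{theorem}\label{t.decomposition}
Let $\cL$ be a positive operator on $L^1(m)$ that preserves integrals. Suppose that, for some $C>0$ and $\theta<1$,
\begin{equation}\label{eq.LY}
\|\cL^nu\|_\sigma\le C\theta^n\|u\|_\sigma+C\|u\|_{L^1}\qquad(u\in H^\sigma,\ n\ge1).
\end{equation}
Then $\cL$ has a spectral gap on $H^\sigma$. There are probability densities $h_1,\dots,h_\ell\in H^\sigma$, carried by disjoint measurable sets and permuted by $\cL$. There is a positive, integral preserving projection $P$ of $L^1$ onto their span, commuting with $\cL$, such that $\cL^n(I-P)$ tends to zero strongly on $L^1$ and exponentially fast in norm on $H^\sigma$.
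\end{theorem}

Suppose that $u\in L^1$ is fixed by some power of $\cL$. Then $u$ lies in the span of the $h_i$, and letting $n\to\infty$ in \eqref{eq.LY} gives
\begin{equation}\label{eq.fixed}
\|u\|_\sigma\le C\|u\|_{L^1}.
\end{equation}

\section{Typical maps are virtually expanding}\label{s.typical}

Fix $\sigma>0$, a set $\cU$ as in Lemma~\ref{l.uniform}, and an integer $R\ge2$. Define
$$
\Delta(g)=\max\{A(g)+c/2,\,0\}.
$$
This function is bounded and upper semicontinuous on $\cU$, and $\Delta(g)<c/2$ means that $A(g)<0$. The main step of the paper is that a small random perturbation contracts $\Delta$ by a fixed factor.

\begin{proposition}\label{p.contract}
There is an integer $q\ge2$ such that, for every $f\in\cU$ and $\tau>0$, the random map $g=f\circ\varphi_\rho^{-1}$ with $\rho=\Lambda^{-4j}$ satisfies
$$
\Delta(g)\le\frac{q}{q+1}\,\Delta(f)+\tau
$$
with probability tending to one as $j\to\infty$.
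\end{proposition}

\begin{proof}
Choose $q\ge2$ with $e^{cq/2}\ge\Lambda^{4d+4D+2}$, and put
$$
k=2d(q+1)+1,\qquad n=qj,\qquad T=e^{-cn/2}.
$$
Write $\varphi=\varphi_\rho$. Take $j$ so large that $f\circ\varphi_0^{-1}\in\cU$ whenever $\varphi_0$ is the composition of a subfamily of the $\psi_o$. Let $Z\subset X$ be a $\Lambda^{-n-j-1}$-dense set with $\#Z\le C\Lambda^{2d(n+j)}$.

\smallskip
\emph{Step 1: an unlikely event.} Let $z\in Z$, and let $o_1,\dots,o_k\in O_\rho$ be pairwise more than $8\rho$ apart. Let $\varphi_0$ be obtained from $\varphi$ by deleting the factors $\psi_{o_1},\dots,\psi_{o_k}$, and put $g_0=f\circ\varphi_0^{-1}$. Let $\mathcal E(z;o_1,\dots,o_k)$ be the event that for each $i$ there is $\zeta_i'\in X$, lying over $B(o_i,3\rho/2)$, with
\begin{equation}\label{eq.event}
\hat g_0^{\,j-1}\hat f(\zeta_i')=z
\qquad\text{and}\qquad
b_n\big(g_0,\hat\varphi(\zeta_i')\big)>T .
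\end{equation}

Condition on all the factors that were not deleted. This fixes $g_0$ and the at most $\Lambda^j$ solutions $\zeta'$ of the first equation in \eqref{eq.event}. If $\zeta'$ lies over $B(o_i,3\rho/2)$, its base point stays in $B(o_i,2\rho)$ while the factors of $\varphi$ are applied. So it does not meet the supports of the other deleted factors. Therefore
$$
\hat\varphi(\zeta')=\hat\alpha\,\hat\psi_{o_i}\,\hat\beta(\zeta'),
$$
where $\alpha$ and $\beta$ are fixed by the conditioning and are $C^2$ close to the identity. Thus the $k$ conditions are independent. By Lemma~\ref{l.local}(2), the law of $\hat\varphi(\zeta')$ has density at most $2\rho^{-D}$. By (U1), the set $\{b_n(g_0,\cdot)>T\}$ has volume at most $Ke^{-cn/2}$. Hence the event has probability at most $(2K\Lambda^j\rho^{-D}e^{-cn/2})^k$.

There are at most $(C\rho^{-d})^k$ choices of the $o_i$. So the union $\mathcal E$ of all these events has probability at most
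$$
C\Lambda^{2d(q+1)j}\big(C\Lambda^{(4d+4D+1)j}e^{-cqj/2}\big)^k\le C^{k+1}\Lambda^{-j}.
$$
This tends to zero. From now on we assume that $\mathcal E$ does not occur.

\smallskip
\emph{Step 2: few preimages are heavy.} Put $\gamma=A(f)+\tau$. For some $l$, the inequality $B_l<e^{\gamma l}$ holds at $f$, hence on a $C^1$ neighbourhood of $f$. By submultiplicativity there is $C_\tau$ such that, for all large $j$,
\begin{equation}\label{eq.apriori}
B_i(g)\le C_\tau e^{\gamma i}\qquad\text{for every }i\ge0 .
\end{equation}
The bound in Lemma~\ref{l.comb}(2) is then at most
$$
\Theta=knKC_\tau^2\,e^{-cj}e^{\gamma(n-j)} .
$$
Fix $z\in Z$, and call $\zeta\in\hat g^{-j}(z)$ \emph{heavy} if $b_n(g,\zeta)>T+\Theta$. We claim that there are fewer than $4kj$ heavy points.

Suppose not. Distinct points of $\hat g^{-j}(z)$ have distinct base points. So Lemma~\ref{l.comb} selects heavy points $\zeta_1,\dots,\zeta_k$, with base points $x_i$ and associated set $Q$. Choose $o_i\in O_\rho$ with $\dist(o_i,x_i)\le\rho$. The $x_i$ are $\Lambda^{-j}$-separated, so the $o_i$ are pairwise more than $8\rho$ apart. Define $g_0$ as in Step 1.

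A point outside $Q$ is at distance at least $5\rho$ from every $o_i$. Hence $g$ and $g_0$ coincide near it. Put $\zeta_i'=\hat\varphi^{-1}(\zeta_i)$. This point lies over $B(o_i,3\rho/2)$, and $\hat f(\zeta_i')=\hat g(\zeta_i)$. By Lemma~\ref{l.comb}(1), it satisfies the first condition in \eqref{eq.event}. Next, a backward orbit of $\zeta_i$ under $\hat g$ that avoids $Q$ is also a backward orbit under $\hat g_0$, with the same weight. By Lemma~\ref{l.comb}(2),
$$
b_n(g_0,\zeta_i)\ge b_n(g,\zeta_i)-\Theta>T .
$$
So $\mathcal E(z;o_1,\dots,o_k)$ occurs. This contradiction proves the claim.

\smallskip
\emph{Step 3: the gain.} We have $b_{n+j}(g,z)=\sum_{\hat g^j\zeta=z}w^j_g(\zeta)\,b_n(g,\zeta)$. Separating the heavy points from the others and using (U1), we get
$$
b_{n+j}(g,z)\le B_j(g)(T+\Theta)+4kjKe^{-cj}B_n(g)\qquad(z\in Z).
$$
By (U3) and \eqref{eq.apriori}, with $C'$ independent of $j$,
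$$
B_{n+j}(g)\le C'j\,\big(e^{\gamma j-cn/2}+e^{\gamma n-cj}\big).
$$
Since $(n+j)A(g)\le\log B_{n+j}(g)$, it follows that
$$
(q+1)A(g)\le\max\{\gamma-cq/2,\ q\gamma-c\}+o(1).
$$
Add $(q+1)c/2$ to both sides and use $\gamma+c/2\le\Delta(f)+\tau$. This gives
$$
(q+1)\big(A(g)+c/2\big)\le q\big(\Delta(f)+\tau\big)+o(1),
$$
which implies the proposition.
\end{proof}

In the next statement $s=0$ is allowed, and then a family is a single map.

\begin{proposition}\label{p.dense}
Let $s\ge0$. Every $C^r$ family $(f_t)_{t\in[0,1]^s}$ in $\cV^r_\sigma$ can be $C^r$ approximated by families for which $\{t:f_t\notin\cG^r_\sigma\}$ has arbitrarily small measure. If the family lies in $\cC^r$, so do the approximating families. In particular, $\cG^r_\sigma$ is dense in $\cV^r_\sigma$, and $\cG^r_\sigma\cap\cC^r$ is dense in $\cV^r_\sigma\cap\cC^r$.
\end{proposition}

\begin{proof}
Let $\cU$ be given by Lemma~\ref{l.uniform} for the compact set $\{f_t\}$. Every neighbourhood of the family contains a neighbourhood $\cW$ that is open in the $C^R$ topology for some finite $R$ with $2\le R\le r$, and whose families take values in $\cU$. In the conservative case, keep in $\cW$ only the families in $\cC^r$. Let $I$ be the infimum of $\int\Delta(g_t)\,dt$ over $(g_t)\in\cW$.

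Take $(g_t)\in\cW$ and $\rho=\Lambda^{-4j}$. For large $j$, the family $(g_t\circ\varphi_\rho^{-1})$ belongs to $\cW$ for every outcome of $\varphi_\rho$. Apply Proposition~\ref{p.contract} for each $t$, then Fubini's theorem and Fatou's lemma for the bounded function $\Delta$. We obtain
$$
I\le\limsup_{j\to\infty}\ \mathbb E\int\Delta(g_t\circ\varphi_\rho^{-1})\,dt\le\frac q{q+1}\int\Delta(g_t)\,dt .
$$
Thus $I\le\frac q{q+1}I$, and $I=0$. Since $\Delta\ge c/2$ outside $\cG^r_\sigma$, Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.families}]
Since $\cG^r$ is open, the set $\{t:f_t\in\cG^r\}$ is open, and each of its compact subsets persists under small perturbations of the family. So the families for which it has measure larger than $1-1/i$ form an open set. By compactness, a family in $\cV^r$ lies in $\cV^r_\sigma$ for some $\sigma<1$. Hence this open set is dense, by Proposition~\ref{p.dense}. Take the intersection over $i\ge1$.
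\end{proof}

\section{Ruelle-Perron-Frobenius operator in $H^\sigma(M)$: spectral gap and statistical consequences}\label{s.gap}

In this section $0<\sigma<r-1$.

\subsection{The spectral gap}

That virtual expansion implies quasi-compactness is Tsujii's theorem \cite{T23}. We include a proof because we need finite smoothness and uniform constants.

\begin{proposition}\label{p.LY}
There is $C_1$, depending only on $M$ and $\sigma$, with the following property. Every $C^r$ local diffeomorphism $F$ has a $C^r$ neighbourhood and a constant $C$ such that, for all $G$ in that neighbourhood,
$$
\|\cL_Gu\|_\sigma\le C_1B_1(F)^{1/2}\|u\|_\sigma+C\|u\|_{L^1}.
$$
\end{proposition}

\begin{proof}
Choose smooth functions $\chi_a$ with $\sum\chi_a^2=1$, supported in very small balls with centres $y_a$. Let $x_{a,i}$ be the preimages of $y_a$ under $F$. If $G$ is close to $F$, then $\chi_a\circ G$ is a sum of functions $\chi_{a,i}$ with disjoint supports near the points $x_{a,i}$. Note that $\sum_{a,i}\chi_{a,i}^2=1$.

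Fix $a$, and put $L_i=DF(x_{a,i})$. In normal charts at $x_{a,i}$ and $y_a$, write $G=L_i\circ\Psi_i$. If the balls are small enough and $G$ is close enough to $F$, then $\|D\Psi_i^{\pm1}\|\le2$, and $a_i=|\det L_i|/J_G$ lies between $1/2$ and $2$. In these charts
\begin{equation}\label{eq.local}
\chi_a\cL_Gu=\sum_i|\det L_i|^{-1}\,v_i\circ L_i^{-1},
\qquad v_i=(a_i\chi_{a,i}u)\circ\Psi_i^{-1}.
\end{equation}
The Fourier transform of this function is $\sum_i\hat v_i(L_i^*\xi)$. By the Cauchy-Schwarz inequality,
\begin{align*}
|\xi|^{2\sigma}\Big|\sum_i\hat v_i(L_i^*\xi)\Big|^2
\le{}&\Big(\sum_i\frac{|\xi|^{2\sigma}}{|\det L_i|\,|L_i^*\xi|^{2\sigma}}\Big)\\
&\times\Big(\sum_i|\det L_i|\,|L_i^*\xi|^{2\sigma}|\hat v_i(L_i^*\xi)|^2\Big).
\end{align*}
The first factor equals $b_1(F,(y_a,\xi/|\xi|))$, so it is at most $B_1(F)$. The integral of the second factor is $\sum_i\int|\eta|^{2\sigma}|\hat v_i(\eta)|^2d\eta$.

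Apply Lemma~\ref{l.sobolev}(2) to each $v_i$, and Lemma~\ref{l.sobolev}(1) to the families $(\chi_a)$ and $(\chi_{a,i})$. Since $\cL_G$ is bounded on $L^2$, we get
$$
\|\cL_Gu\|_\sigma^2\le C_0'B_1(F)\|u\|_\sigma^2+C\|u\|_{L^2}^2 ,
$$
where $C_0'$ depends only on $M$ and $\sigma$, and $C$ is uniform in $G$. The compactness of $H^\sigma\subset L^2$ gives $\|u\|_{L^2}\le\epsilon\|u\|_\sigma+C_\epsilon\|u\|_{L^1}$ for every $\epsilon>0$. This completes the proof.
\end{proof}

\begin{corollary}\label{c.LY}
Every $f\in\cG^r_\sigma$ has a $C^r$ neighbourhood $\cN$ such that \eqref{eq.LY} holds, with the same constants, for $\cL_\nu$ and every probability $\nu$ on $\cN$.
\end{corollary}

\begin{proof}
Choose $l$ with $C_1B_l(f)^{1/2}\le1/2$, and apply Proposition~\ref{p.LY} to $F=f^l$ and to $F=f$. If $\cN$ is small, every composition $G$ of $l$ maps of $\cN$ satisfies
$$
\|\cL_Gu\|_\sigma\le\tfrac12\|u\|_\sigma+C\|u\|_{L^1},
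$$
and the operators $\cL_g$, $g\in\cN$, are uniformly bounded on $H^\sigma$. Iterating gives the bound in \eqref{eq.LY} for every product $\cL_{g_n}\cdots\cL_{g_1}$. Integrate it with respect to $\nu^{\otimes n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.gap}]
Part (2) follows from Proposition~\ref{p.dense}, Corollary~\ref{c.LY} and Theorem~\ref{t.decomposition}.

For part (1), let $F=f^n$ and $(x,\eta)\in X$. Write $F=L\circ\Psi$ in normal charts at $x$ and $F(x)$, with $L=DF(x)$. Take a smooth $\chi$ with small support near $0$ and $\|\chi\|_{L^2}=1$, and put
$$
v_N=N^{-\sigma}\chi\,e^{\sqrt{-1}N\langle\eta,\cdot\rangle},
\qquad
u_N=\frac{J_F}{|\det L|}\,v_N\circ\Psi .
$$
Then $u_N\to0$ in $L^2$ as $N\to\infty$. By Lemma~\ref{l.sobolev}(2), $\limsup\|u_N\|_\sigma$ is bounded by a constant depending only on $M$ and $\sigma$. In particular $u_N\to0$ weakly in $H^\sigma$. As in \eqref{eq.local}, $\cL_Fu_N=|\det L|^{-1}v_N\circ L^{-1}$. The norm of this function in $H^\sigma(\R^d)$ tends to a fixed multiple of
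$$
|\det L|^{-1/2}\,|(L^*)^{-1}\eta|^\sigma=w^n_f(x,\eta)^{1/2}.
$$
So the distance from $\cL_f^n$ to the compact operators is at least $C^{-1}(\max w^n_f)^{1/2}$, with $C$ independent of $n$. If there is a spectral gap, this distance tends to zero. Hence $\max w^n_f<1$ for some $n$, that is, $f\in\cV^r_\sigma$.
\end{proof}

\subsection{Consequences of the spectral gap}

\begin{proof}[Proof of Corollary~\ref{cor.decay}]
Apply Theorem~\ref{t.decomposition} to $\cL_f$. Put $\mu_i=h_im$, and let $p$ be the order of the permutation. The average of the $\mu_i$ over one cycle is an invariant probability. These averages are mutually singular, and every absolutely continuous invariant probability is a convex combination of them. So they are ergodic.

Let $E$ be the complement of the union of their basins. Then $f^{-1}E=E$, and $\mu_i(E)=0$ for every $i$. Hence
$$
m(E)=\int_E\cL_f^n1\,dm=\int_E\cL_f^n(I-P)1\,dm\longrightarrow0 .
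$$
So these averages are exactly the physical measures.

Let $v$ be smooth. Since $|\cL_f^{pn}(vh_i)|\le\|v\|_{L^\infty}h_i$, we have $P(vh_i)=h_i\int v\,d\mu_i$. The correlation in the statement therefore equals
$$
\int u\,\cL_f^{pn}(I-P)(vh_i)\,dm,
$$
and it is at most $C\theta^n\|u\|_{L^\infty}\|vh_i\|_\sigma$. If $v$ is only $C^\alpha$, mollify it at scale $\delta$. This changes $v$ by $O(\delta^\alpha\|v\|_{C^\alpha})$ uniformly, and the mollified function $v_\delta$ satisfies $\|v_\delta h_i\|_\sigma\le C\delta^{-\sigma-1}\|v\|_{C^\alpha}$. Choose $\delta$ with $\delta^{\alpha+\sigma+1}=\theta^n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.clt}]
Let $\mu_i$ be a component of $\mu$, and put $V=\sum_{l<p}v\circ f^l-p\int v\,d\mu$. This function is H\"older and has zero mean for $\mu_i$. Let $V_n$ be its conditional expectation with respect to $f^{-pn}$ of the Borel $\sigma$-algebra. By duality, Corollary~\ref{cor.decay} gives $\|V_n\|_{L^1(\mu_i)}\le C\theta^n$. Since $|V_n|\le\|V\|_{L^\infty}$, it follows that $\sum_n\|V_n\|_{L^2(\mu_i)}<\infty$. By Gordin's theorem \cite{Go}, this summability implies the central limit theorem for $V$ and the ergodic system $(f^p,\mu_i)$. Shifting time by a bounded amount changes Birkhoff sums by a bounded amount. Hence the limit law is the same for all the components of $\mu$, and the convergence holds along all integers.
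\end{proof}

\section{Strong stability results}\label{s.stability}

\subsection{Deterministic and random perturbations}

Let $f\in\cG^r_\sigma$ with $0<\sigma<r-1$, and let $\Pi_f=\frac1p\sum_{i<p}\cL_f^iP$. This is a positive, integral preserving projection onto $\ker(\cL_f-I)$. The next lemma is a simple instance of the perturbation argument of Keller and Liverani \cite{KL}.

\begin{lemma}\label{l.stability}
There are a neighbourhood $\cN$ of $f$ and $C,\kappa>0$ with the following property. If $\nu$ is a probability on $\cN$ supported within $C^1$ distance $\varepsilon$ of $f$, and $\cL_\nu u=u\in L^1$, then
$$
\|u-\Pi_fu\|_{L^1}\le C\varepsilon^\kappa\|u\|_{L^1}.
$$
\end{lemma}

\begin{proof}
Pairing the preimages under $f$ and under a nearby map gives $\|(\cL_\nu-\cL_f)v\|_{L^1}\le C\varepsilon\|v\|_{C^1}$. Given $v\in H^\sigma$, its mollification at scale $\delta$ satisfies
$$
\|v-v_\delta\|_{L^1}\le C\delta^{\min(\sigma,1)}\|v\|_\sigma,
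\qquad
\|v_\delta\|_{C^1}\le C\delta^{-d-1}\|v\|_\sigma .
$$
Taking for $\delta$ a small power of $\varepsilon$, we get $\|(\cL_\nu-\cL_f)v\|_{L^1}\le C\varepsilon^{2\kappa}\|v\|_\sigma$ for some $\kappa>0$.

By Corollary~\ref{c.LY} and \eqref{eq.fixed}, $\|u\|_\sigma\le C\|u\|_{L^1}$. Hence $\|\cL_fu-u\|_{L^1}\le C\varepsilon^{2\kappa}\|u\|_{L^1}$, and so $\|\cL_f^nu-u\|_{L^1}\le Cn\varepsilon^{2\kappa}\|u\|_{L^1}$. Averaging over $p$ consecutive values of $n$ gives
$$
\|u-\Pi_fu\|_{L^1}\le C\big((n+p)\varepsilon^{2\kappa}+\theta^n\big)\|u\|_{L^1}.
$$
Take for $n$ a large multiple of $|\log\varepsilon|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.stability}]
The gap and the existence of a stationary density follow from Corollary~\ref{c.LY} and Theorem~\ref{t.decomposition}. If $\cN$ is small, Lemma~\ref{l.stability} shows that $\Pi_f$ is injective on $\ker(\cL_\nu-I)$. This bounds the dimension. If $u$ is a probability density, then $\Pi_fu$ is a convex combination of the densities of the physical measures of $f$. So the last assertion is Lemma~\ref{l.stability}.
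\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.response}]
The first assertion follows from Theorem~\ref{thm.gap} and $\cV^\infty_\sigma\subset\cV^\infty_{\sigma'}$. By Theorem~\ref{thm.stability}, $f_t$ has a unique invariant density $h_t$ for small $t$, and $h_t\to h_0$ in $L^1$. By \eqref{eq.fixed} the $h_t$ are bounded in $H^\sigma$, so they converge in $H^{\sigma'+1}$.

Since $f$ is a covering, we can write $f_t=f\circ\phi_t$, where $\phi_t$ is a smooth curve of diffeomorphisms with $\phi_0=\id$. Put $Y_t=(\partial_t\phi_t)\circ\phi_t^{-1}$, so that $Y_0=Y$. Then
$$
(I-\cL_f)(h_t-h_0)=\cL_f(\cL_{\phi_t}-I)h_t
=-\cL_f\int_0^t\dv\big(Y_{t'}\,\cL_{\phi_{t'}}h_t\big)\,dt' .
$$
The operators $\cL_{\phi_t}$ are uniformly bounded and strongly continuous on $H^{\sigma'+1}$. So the right side, divided by $t$, tends to $-\cL_f\dv(h_0Y)$ in $H^{\sigma'}$. On that space, $1$ is a simple isolated eigenvalue of $\cL_f$, with projection $u\mapsto h_0\int u\,dm$. Hence $I-\cL_f$ is invertible on the functions of zero mean, and the formula follows.
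\end{proof}

\subsection{Conservative maps}

We first record a fact of Kupka-Smale type.

\begin{lemma}\label{l.KS}
The maps with countably many periodic points are dense in $\cC^r$.
\end{lemma}

\begin{proof}
Fix $t,i\ge1$. Consider the points $x=f^t(x)$ whose first $t$ iterates are pairwise at least $1/i$ apart. The condition that $1$ is not an eigenvalue of $Df^t(x)$ at any of them is open in $f$. To see that it is dense, consider the finite-dimensional family $g=f\circ\varphi_\rho^{-1}$, with $\rho$ much smaller than $1/i$. At a periodic point whose orbit is $1/(2i)$-separated, some factor $\psi_o$ affects only the point $x$ of the orbit. By Lemma~\ref{l.local}(2), its parameter moves $g^t(x)$ in every direction. The parametric transversality theorem gives the density. Since $\cC^r$ is a Baire space, a dense set of maps satisfies all these conditions. For such a map, the points of each minimal period form a discrete set.
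\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.conservative}]
By Proposition~\ref{p.dense}, $\cG^r\cap\cC^r$ is open and dense in $\cC^r$. For $g$ in this set, let $\ell(g)$ be the number of densities in Theorem~\ref{t.decomposition}, and let $\cP_g$ be their span. By Corollary~\ref{cor.decay}, it suffices to prove that the condition $\ell=1$ is open and dense.

\smallskip
\emph{Step 1: semicontinuity.} Fix $f\in\cG^r_\sigma\cap\cC^r$ with $\sigma<1$, and let $g\in\cC^r$ be close to $f$. Since $\cL_g1=1$, the space $\cP_g$ contains the constants. So it is spanned by the indicator functions of a partition of $M$, and $\cL_g$ permutes these functions. It follows that
\begin{equation}\label{eq.fibres}
u=(\cL_gu)\circ g\quad\text{almost everywhere, for every }u\in\cP_g .
\end{equation}
If $E$ is an atom of the partition, \eqref{eq.fixed} gives $m(E)^{1/2}\le Cm(E)$. So the atoms have volume bounded below, uniformly in $g$. In particular $\ell(g)$ is bounded, and there is one $p$ with $\cP_g=\ker(\cL_g^p-I)$ for all $g$ near $f$.

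Let $P$ be the projection onto $\cP_f$. Lemma~\ref{l.stability}, applied to $f^p$ and $g^p$, gives $\|u-Pu\|_{L^1}\le\frac12\|u\|_{L^1}$ on $\cP_g$ when $g$ is close enough to $f$. Hence $\ell(g)\le\ell(f)$, and the condition $\ell=1$ is open. If $\ell(g)=\ell(f)$, then for each atom $E$ of $f$ there is $u\in\cP_g$ with
\begin{equation}\label{eq.u}
Pu=\one_E,\qquad\|u\|_{L^\infty}+\|u\|_\sigma\le C_2,
\end{equation}
where $C_2$ does not depend on $g$.

\smallskip
\emph{Step 2: choice of a perturbation.} Suppose that the condition $\ell=1$ is not dense. Minimizing $\ell$ over an open set where it fails, we find an open set on which $\ell$ is constant and at least $2$. By Lemma~\ref{l.KS}, choose $f$ in it with countably many periodic points. Choose a finite $R$, with $2\le R\le r$, such that all the maps of $\cC^r$ that are $C^R$ close to $f$ belong to this open set and satisfy Step 1. Fix an atom $E$ of $f$, so that $0<m(E)<1$.

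Let $\lambda=\max J_f^{-1}<1$, and fix $n_0$ with $\sum_{t>n_0}\lambda^t\le1/(20C_2)$. The set
$$
S=\{x: f^{t+1}(x)=f(x)\text{ for some }1\le t\le n_0\}
$$
is closed and countable. Since $d\ge2$, there is a path in $M\setminus S$ from a density point of $E$ to a density point of its complement. By continuity, for every small $\rho$ there is a point $o$ on this path such that $E$ fills exactly half of $B(o,\rho)$. Lemma~\ref{l.local}(3) gives $\psi$, supported in $B=B(o,4\rho)$, with
\begin{equation}\label{eq.defect}
m(E\triangle\psi^{-1}E)\ge\rho^D .
\end{equation}
Put $g=f\circ\psi^{-1}$. For small $\rho$ we have $\ell(g)=\ell(f)$, so there is $u\in\cP_g$ satisfying \eqref{eq.u}.

\smallskip
\emph{Step 3: $u$ is close to $\one_E$ on the set $B'=f^{-1}(f(B))$.} Let $n=p\lceil(\log\rho)^2\rceil$. Give each backward orbit of length $n$ from a point $y$ the weight $1/J^n$. The total weight is one, both for $f$ and for $g$. The backward orbits that avoid $B$ at all times $1,\dots,n$ are the same for the two maps, with the same weights. Since $\cL_g^nu=u$, we get almost everywhere
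$$
|u-\cL_f^nu|\le2C_2\sum_{t=1}^n\cL_f^t\one_B .
$$

The path is compact and disjoint from $S$. So, for small $\rho$, the set $f^t(B)$ is disjoint from $B'$ for $1\le t\le n_0$, and the first $n_0$ terms of the sum vanish on $B'$. Take $\Lambda$ as in (U2) for $f$, and let $j$ be the largest integer with $\Lambda^{-j}>8\rho$. For $t\le j$ the map $f^t$ is injective on $B$, so $\cL_f^t\one_B\le\lambda^t$. For $t>j$ we have $\cL_f^t\one_B\le\lambda^j$, because $\cL_f1=1$. Now $n\lambda^j\to0$ as $\rho\to0$. Hence, for small $\rho$,
$$
|u-\cL_f^nu|\le1/5\quad\text{almost everywhere on }B' .
$$
On the other hand, $\|\cL_f^nu-\one_E\|_{L^1}\le C\theta^n$ by \eqref{eq.u}. Therefore the set
$$
N=\{y\in B':|u(y)-\one_E(y)|\ge1/2\}
$$
has volume $O(\theta^n)$.

\smallskip
\emph{Step 4: the contradiction.} Since $\deg f\ge2$, another inverse branch of $f$ defines an injective map $x\mapsto x'$ from $B$ to $B'\setminus B$, with $f(x')=f(x)$ and with Jacobian bounded above and below. We have $g(\psi x)=f(x)=g(x')$. Applying \eqref{eq.fibres} to $g$ and to $f$, we get
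$$
u(\psi x)=u(x')\qquad\text{and}\qquad\one_E(x)=\one_E(x')
$$
for almost every $x\in B$. If neither $\psi x$ nor $x'$ lies in $N$, then $|\one_E(\psi x)-\one_E(x)|<1$, so these two values are equal. Hence $m(E\triangle\psi^{-1}E)=O(\theta^n)$. But $\theta^n$ tends to zero faster than any power of $\rho$, and this contradicts \eqref{eq.defect}.
\end{proof}

\section{Examples}\label{s.examples}

\begin{example}[Weak contraction]
Let $h$ be a smooth circle covering of degree two, with an attracting fixed point and $\min h'=1/L<1$. Put $f(x,y)=(2x,h(y))$ on $\mathbb T^2$. This is a deformation of a linear expanding map, as in the examples of \cite{CV}. The potential $-\log J_f$ oscillates by more than $\log2$, and it does not satisfy the smallness condition of that paper. The map has a singular physical measure, carried by an attracting circle.

We have $f\in\cV^\infty_\sigma$ as soon as $L^{1+2\sigma}<2$. So, for an open and dense set of maps near $f$, all the physical measures have densities in $H^\sigma$ and mix exponentially up to a period. For $L$ close to $1$ the exponent $\sigma$ is large. Then the densities are as smooth as we like, and Theorem~\ref{thm.response} is available.
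\end{example}

\begin{example}[Exceptional maps]
Let $h$ be a diffeomorphism of a closed manifold $N$ with infinitely many attracting periodic orbits. For a large integer $l$, the map $f(x,y)=(lx,h(y))$ of $S^1\times N$ is volume expanding. Each attracting orbit gives a physical measure of $f$. So Corollary~\ref{cor.decay} does not extend to all of $\cV^r$. By Theorem~\ref{thm.gap}, an arbitrarily small perturbation of $f$ has finitely many physical measures, and so do all the maps near that perturbation.
\end{example}

\begin{example}[Conservative maps]
Theorem~\ref{thm.conservative} applies near every linear endomorphism of $\mathbb T^d$ with $|\det|\ge2$, whatever its eigenvalues. It also applies near $(x,y)\mapsto(2x,h(y))$ for every smooth volume preserving diffeomorphism $h$ of $N$, including the identity and maps with KAM islands. Each of these maps is a $C^\infty$ limit of volume preserving maps that are stably exponentially mixing.
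\end{example}

\end{document}
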